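\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Kn}{\mathrm{K\!n}}
\newcommand{\lv}{\langle v\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}
\title[Strange attractors for the Boltzmann equation]{Strange attractors and universal dynamics for the Boltzmann equation in a rotating container}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study a hard-sphere gas in a ball or between two concentric spheres, driven by time-independent wall data through Maxwell's boundary condition. We prove that the dynamics can be chaotic at every Knudsen number. More precisely, every orientation-preserving embedding of the three-dimensional ball into $\R^3$ is approximated in $C^r$ by a return map of the Boltzmann flow on an exponentially attracting invariant manifold. For suitable wall data, the equation also has an asymptotically stable Lorenz attractor. The wall velocity and temperature are arbitrarily close to those of a fast isothermal rigid rotation, and the accommodation coefficient is small, positive and non-uniform. The solutions on the manifold are non-negative and have Gaussian tails. For the proof, we reduce the equation to an ordinary differential system for the angular momentum and the energy, working in an $L^\infty$ space whose weight vanishes at grazing incidence. We then use the centrifugal stratification of the gas to prescribe this system through the wall data.
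\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background}
The $H$-theorem drives an isolated rarefied gas towards a Maxwellian. This mechanism is lost when the walls shear the gas or have different temperatures. A basic question of non-equilibrium kinetic theory is therefore which motions can be sustained by time-independent walls, cf.~\cite{EM}.

Rigorous results mainly concern steady states. For weak forcing, a locally unique and exponentially stable steady state is known in several settings: see \cite{EGKM,Med} for non-isothermal walls and \cite{CZ,DLY} for plane Couette flow. Our starting point is the work of Duan, Wang and Wang \cite{DWW}. They constructed the steady flow between two coaxial, diffusely reflecting cylinders with a small relative speed, and proved its stability under radial perturbations. For small Knudsen numbers, Arkeryd and Nouri \cite{AN05,AN06} found multiple steady solutions and a Taylor--Couette type bifurcation with given inflow, and the stability of Rayleigh--B\'enard rolls was proved in \cite{AEMN}. Simulations indicate much richer behavior, including chaotic regimes \cite{SRC}. We know of no proof that the Boltzmann equation with time-independent data has chaotic solutions.

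We give such a proof for rotating spherical containers, and show that the return maps which occur are dense among all orientation-preserving embeddings of the three-dimensional ball. The walls are nearly specular. This regime has been studied asymptotically and numerically for cylindrical Couette flow in \cite{AYNG}; see \cite{BG,GJZ} for the theory of Maxwell's condition near equilibrium. Realizing prescribed dynamics inside a partial differential equation is an idea developed for parabolic equations in \cite{Pol,Vak} and for ideal fluids in \cite{BFP,Tao}. Universality in terms of rescaled return maps is taken from \cite{Tur}.

\subsection{Reformulation of problem}
Let $D=\{x\in\R^3:r_1<|x|<1\}$ with $0<r_1<1$, or let $D$ be the unit ball, in which case we put $r_1=0$. Let $n$ be the outward normal and $\gamma_\pm=\{(x,v)\in\partial D\times\R^3:\pm v\cdot n>0\}$. We consider
\begin{equation}\label{1.1}
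\partial_tF+v\cdot\nabla_xF=\frac1{\Kn}Q(F,F),\qquad \int_D\int_{\R^3}F\dd v\dd x=1,
\end{equation}
where $\Kn>0$ is arbitrary and $Q(f,g)=Q^+(f,g)-f\,\nu[g]$ is the hard-sphere operator,
\[
Q^+(f,g)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|f(v')g(v_*')\frac{\mathrm d\sigma}{4\pi}\dd v_*,\qquad \nu[g]=\int_{\R^3}|v-v_*|g(v_*)\dd v_*,
\]
with $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. On $\gamma_-$ we impose Maxwell's condition
\begin{equation}\label{1.2}
F(t,x,v)=(1-\delta a(x))F(t,x,\mathcal R_xv)+\delta a(x)\mu_w(x,v)J[F](t,x),
\end{equation}
where $\mathcal R_xv=v-2(v\cdot n)n$ and
\[
J[F]=\int_{u\cdot n>0}F(t,x,u)\,u\cdot n\dd u,\qquad \mu_w=\frac1{2\pi T_w^2}e^{-\frac{|v-U_w|^2}{2T_w}}.
\]
The \emph{wall data} are smooth time-independent functions $a>0$, $T_w>0$ and $U_w$ on $\partial D$, with $U_w\cdot n=0$. The accommodation coefficient is $\delta a$, and $\delta>0$ is a small parameter.

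The speed $|v|$ and the quantity
\[
\kappa(x,v)=\big(1-|x\times v|^2/|v|^2\big)^{1/2}
\]
are constant along the billiard trajectories in $D$. On the outer sphere, $\kappa$ is the cosine of the angle of incidence. Let $\Xi$ be the set of $(x,v)\in(\overline D\times\R^3)\setminus\gamma_-$ with $v\ne0$ and $\kappa>0$. Let $\X$ be the Banach space of Borel functions on $\Xi$ with
\begin{equation}\label{1.3}
\|h\|=\sup_\Xi\kappa^{1/4}w^{-1}|h|<\infty,\qquad w(v)=e^{-|v|^2/3}.
\end{equation}
A \emph{solution} is a Borel function of $(t,x,v)$, bounded in $\X$ on bounded time intervals, which satisfies \eqref{1.1} along the free flights of every trajectory and \eqref{1.2} at each reflection. The solutions below are unique in the class described in Lemma \ref{lem2.2}.

\subsection{Asymptotic analysis}
For $\delta=0$, the angular momentum and the energy
\[
m(F)=(L,E)=\iint F\phi\dd v\dd x\in\R^4,\qquad \phi=\big(x\times v,\tfrac12|v|^2\big),
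\]
are conserved. The rotating Maxwellians
\begin{equation}\label{1.4}
M=\frac{e^{|\Omega\times x|^2/2T}}{I(s)}\,\frac{e^{-|v-\Omega\times x|^2/2T}}{(2\pi T)^{3/2}},\qquad s=\frac{|\Omega|^2}{2T},\qquad I(s)=\int_De^{s(x_1^2+x_2^2)}\dd x,
\end{equation}
are steady solutions. They form an exponential family with natural parameters $(\Omega/T,-1/T)$, so $(\Omega,T)\mapsto m(M)$ is a diffeomorphism onto an open set. Let $\mathcal P$ be the image of $\R^3\times(\frac78,\frac98)$. For $p\in\mathcal P$, let $M_p$ be the Maxwellian with $m(M_p)=p$.

For $\delta>0$, Green's formula gives $\frac{\mathrm d}{\mathrm dt}m(F)=\delta\,\mathbf b(F)$, where
\begin{equation}\label{1.5}
\mathbf b(F)=\int_{\gamma_+}a\,(\phi_w-\phi)F\,v\cdot n\dd v\dd S,\qquad \phi_w=\big(x\times U_w,\,2T_w+\tfrac12|U_w|^2\big).
\end{equation}
One thus expects $F\approx M_{p(\delta t)}$ with $\dot p=G(p):=\mathbf b(M_p)$. Explicitly, this system is
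\begin{equation}\label{1.6}
\left\{\begin{aligned}
\dot L&=\int_{\partial D}aJ[M_p]\;x\times(U_w-\Omega\times x)\dd S,\\
\dot E-\Omega\cdot\dot L&=\int_{\partial D}aJ[M_p]\Big\{2(T_w-T)+\tfrac12|U_w-\Omega\times x|^2\Big\}\dd S.
\end{aligned}\right.
\end{equation}
It does not involve $\Kn$. The following definition describes the sense in which an ordinary differential equation will be part of the Boltzmann dynamics.

\begin{definition}\label{def1.1}
Let $Z$ be a $C^r$ vector field near a compact set $\mathcal K\subset\R^k$. We say that \eqref{1.1}--\eqref{1.2} \emph{carries $Z$ on $\mathcal K$} if there are a $C^r$ embedding $\mathcal E$ of a neighborhood of $\mathcal K$ into $\X$ and positive constants $c,C,\lambda,\rho_0$ with the following properties.

{\rm(E1)} Each $\mathcal E(z)$ has unit mass and satisfies $0\le\mathcal E(z)\le Cw$. If $\dot z=Z(z)$, then $\mathcal E(z(ct))$ is a solution as long as $z(ct)$ stays in $\mathcal K$.

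{\rm(E2)} Let $z_0\in\mathcal K$, and let $F_0\ge0$ have unit mass and $d=\|F_0-\mathcal E(z_0)\|\le\rho_0$. Then there is an orbit $z$ of $Z$ with $|z(0)-z_0|\le Cd$ such that, as long as $z(ct)$ stays in $\mathcal K$, the solution $F$ with data $F_0$ exists, is non-negative, and satisfies
\[
\|F(t)-\mathcal E(z(ct))\|\le Cd\,e^{-\lambda t}.
\]
\end{definition}

This property is preserved by smooth changes of coordinates and by multiplying $Z$ by a positive constant. If $\Lambda\subset\operatorname{int}\mathcal K$ is a compact, invariant, asymptotically stable set of $Z$, then by (E2) the set $\mathcal E(\Lambda)$ is asymptotically stable among non-negative data of unit mass.

\subsection{Main results}
Let $\mathbb B$ be the closed unit ball of $\R^3$. Our first result says that the return map can be prescribed up to any given error.

\begin{theorem}\label{thm1}
Let $0\le r_1<1$, $r\in\mathbb N$ and $\varepsilon>0$, and let $\psi:\mathbb B\to\R^3$ be a smooth orientation-preserving embedding. There exist $\omega>0$ and wall data satisfying
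\begin{equation}\label{1.7}
\|U_w-\omega e_3\times x\|_{C^r(\partial D)}+\|T_w-1\|_{C^r(\partial D)}\le\varepsilon
\end{equation}
such that, for every $\Kn>0$ and all $0<\delta<\delta_*(\Kn)$, the problem \eqref{1.1}--\eqref{1.2} carries a vector field $Z$ on a closed ball $\mathcal K\subset\R^4$ with the following property. The field $Z$ has a cross-section $\Sigma$, identified with an open ball of $\R^3$ containing $\mathbb B$. Every orbit starting in $\mathbb B$ returns to $\Sigma$ inside $\operatorname{int}\mathcal K$, and the first return map $\psi_\delta$ satisfies
\[
\|\psi_\delta-\psi\|_{C^r(\mathbb B)}\le\varepsilon.
\]
\end{theorem}

\begin{remark}
Every $C^r$-robust phenomenon of such maps therefore occurs in the Boltzmann equation. For example, let $\psi$ be the product of Plykin's map of the disk \cite{Pl} and a contraction. By structural stability, \eqref{1.1}--\eqref{1.2} then has a uniformly hyperbolic strange attractor. Horseshoes with two positive Lyapunov exponents and persistent homoclinic tangencies are obtained in the same way.
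\end{remark}

The second result realizes three-dimensional flows themselves, including their equilibria.

\begin{theorem}\label{thm2}
Let $0\le r_1<1$, $r\in\mathbb N$ and $\varepsilon>0$. Let $V$ be a vector field on $\R^3$ whose components are harmonic polynomials, and let $\mathcal K\subset\R^3$ be a closed ball. There exist $\omega>0$ and wall data satisfying \eqref{1.7} such that, for every $\Kn>0$ and all $0<\delta<\delta_*(\Kn)$, the problem \eqref{1.1}--\eqref{1.2} carries on $\mathcal K$ a field $Z$ with $\|Z-V\|_{C^r(\mathcal K)}\le\varepsilon$.

In particular, for suitable wall data there is a compact, invariant, asymptotically stable set $\mathcal A\subset\X$ of non-negative densities on which the Boltzmann flow is conjugate to a Lorenz attractor, up to a constant rescaling of time. The flow on $\mathcal A$ has a dense orbit and positive topological entropy.
\end{theorem}

\begin{remark}
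The invariant manifolds are parametrized by $(L,E)$, so the chaos is visible in the total angular momentum and energy. We need $\omega$ large, $a$ non-uniform and $\delta$ small. We make no claim about completely diffuse walls or about the cylinders of \cite{DWW}. Only the last assertion of Theorem \ref{thm2} uses a computer-assisted result, namely \cite{Tu}.
\end{remark}

The proof rests on three points.

(i) The wall term is not a small perturbation in $L^\infty$. A nearly grazing molecule hits the wall about $1/\kappa$ times between two collisions, so it is fully accommodated when $\kappa\lesssim\delta$. In the norm \eqref{1.3}, the re-emitted molecules contribute only $O(\delta^{1/4})$, and the gain term $Q^+$ removes the singularity of the weight. The function $\kappa$ is a normalized form of the kinetic distance of \cite{GKTT}.

(ii) We need exponential decay for the specular problem linearized at a rapidly rotating Maxwellian. Such Maxwellians were studied by Kim and Yun \cite{KY}. To cover the shell and the singular weight, we give a direct proof by compactness, based on the iterated Duhamel formula of Guo \cite{Guo}.

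(iii) On the outer sphere, $J[M_p]$ is proportional to $e^{-(\Omega\cdot x)^2/2T}$. For large $|\Omega|$, it reacts strongly to small changes of $(\Omega,T)$, and \eqref{1.6} becomes a Laplace transform of the wall data. On small scales, these transforms approximate harmonic polynomials. A divergence constraint and the friction at the wall remain, and we use the friction itself to gain control of the fourth variable.

Sections \ref{sec2}--\ref{sec4} justify \eqref{1.6}. The wall data are constructed in Section \ref{sec5}, and the theorems are proved in Sections \ref{sec6} and \ref{sec7}. Appendix \ref{appA} contains the collision estimates and a slow manifold lemma.

\emph{Notations}. We write $\lv=(1+|v|^2)^{1/2}$ and $\X_0=\{h\in\X:\iint h=0,\ m(h)=0\}$. From now on, the factor $1/\Kn$ is included in $Q^+$ and $\nu[\cdot]$. Constants $C$ may depend on $\Kn$ and on the wall data, but not on $\delta$.

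\section{The linearized and truncated systems}\label{sec2}

In Sections \ref{sec2}--\ref{sec4} we fix wall data with $T_w\le\frac98$, a compact set $\mathcal K\subset\mathcal P$, and an open set $O$ with $\mathcal K\subset O\Subset\mathcal P$. All estimates are uniform in $p\in\overline O$. The functions $\mu_w$, $M_p$ and each $p$-derivative of $M_p$ are bounded by $Ce^{-2|v|^2/5}$. The functionals $m$ and $\mathbf b$ are bounded on $\X$, and $|J[h]|\le C\|h\|$. We put
\[
\nu=\nu[M_p]\ge\nu_0\lv,\qquad Kh=2Q^+(h,M_p)-M_p\,\nu[h],
\]
where $\nu_0>0$. Since $Q^+$ is symmetric, $K-\nu$ is the linearized collision operator.

Let $\Phi_{-t}(x,v)=(\mathscr X(-t),\mathscr V(-t))$ be the backward billiard trajectory of $(x,v)\in\Xi$. Let $0<t_1<t_2<\cdots$ be its backward reflection times and $x_j$ the reflection points. We take $\Phi_{-t_j}\in\gamma_+$ and put $v_j=\mathcal R_{x_j}\mathscr V(-t_j)$. A free flight between two points of the outer sphere has length $2\kappa$, and any other has length at least $1-r_1$. Hence
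\begin{equation}\label{2.1}
t_{j+1}-t_j\ge(1-r_1)\kappa/|v|.
\end{equation}
With $e(t)=\exp\{-\int_0^t\nu(\Phi_{-s})\dd s\}\prod_{t_j\le t}(1-\delta a(x_j))$, define
\begin{gather*}
S_\delta(t)h=e(t)\,h\circ\Phi_{-t},\qquad \mathcal I_\delta g(t)=\int_0^tS_\delta(t-s)g(s)\dd s,\\
\mathcal B_\delta\varphi(t)=\sum_{t_j\le t}e(t_j-)\,\delta a(x_j)\,\varphi(t-t_j,x_j,v_j).
\end{gather*}
Then $h=S_\delta h_0+\mathcal I_\delta g+\mathcal B_\delta\varphi$ is the solution of $(\partial_t+v\cdot\nabla_x+\nu)h=g$ with initial data $h_0$ and with $h=(1-\delta a)h(\mathcal R_xv)+\delta a\varphi$ on $\gamma_-$.

\begin{lemma}\label{lem2.1}
{\rm1)} The operators $S_\delta(t)$ and $S_\delta(t)-S_0(t)$ have norm at most $e^{-\nu_0t}$ on $\X$, and
\begin{equation}\label{2.2}
|(S_\delta-S_0)(t)h|\le C(\delta/\kappa)^{1/4}e^{-\nu_0\lv t/2}|h\circ\Phi_{-t}|.
\end{equation}
{\rm2)} Let $\vartheta\ge0$. If $|g(t)|\le e^{\vartheta t}\lv\kappa^{-1/4}w$, then $\|\mathcal I_\delta g(t)\|\le Ce^{\vartheta t}$. If $\lv$ is replaced by $\lv^{1/2}$, then $\|\mathcal I_\delta g(t)\|\le C(1+\vartheta)^{-1/2}e^{\vartheta t}$.

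{\rm3)} If $|\varphi|\le w$, then $|\mathcal B_\delta\varphi|\le\min\{1,C\delta/\kappa\}\,w$. In particular, $\|\mathcal B_\delta\varphi\|\le C\delta^{1/4}$.

Parts {\rm2)} and {\rm3)} remain true if $\nu$ is replaced by any time-dependent rate that is at least $\nu_0\lv/2$.
\end{lemma}

\noindent\textbf{Proof}. The weights $\kappa$, $w$ and $\lv$ are constant along trajectories. This gives 2) and the norm bounds in 1). By \eqref{2.1}, the number of $t_j\le t$ is at most $C(1+|v|t)/\kappa$. Thus
\[
0\le1-\prod_{t_j\le t}(1-\delta a(x_j))\le\min\{1,C\delta(1+|v|t)/\kappa\},
\]
and \eqref{2.2} follows. The sum $\sum_je(t_j-)\delta a(x_j)$ is at most $1$ by telescoping. By \eqref{2.1}, it is also at most $C\delta\sum_je^{-\nu_0|v|t_j/2}\le C\delta/\kappa$. This proves 3). \hfill$\square$

\medskip
We next stop the drift of $m(F)$ away from $\mathcal K$, in a way that preserves positivity. Choose $\chi\in C_c^\infty(O;[0,1])$ with $\chi=1$ near $\mathcal K$, and consider
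\begin{equation}\label{2.3}
\begin{gathered}
\partial_tF+v\cdot\nabla_xF=Q(F,F)+\delta\mathcal N(F),\\
\mathcal N(F)=\big(1-\chi(m(F))\big)\,\Gamma\,\big(M_{m(F)-\mathbf b(F)/\Gamma}-F\big),
\end{gathered}
\end{equation}
together with \eqref{1.2}. We fix the constant $\Gamma$ so large that the index of the Maxwellian stays in a compact subset of $\mathcal P$ for $F$ in a small $\X$-neighborhood of $\{M_p:p\in\overline O\}$. There $\mathcal N$ is smooth, with bounded derivatives. By Green's formula, \eqref{2.3} preserves unit mass, and for such solutions
\begin{equation}\label{2.4}
m(F(t))=m(F_0)+\delta\int_0^t\chi(m(F(s)))\,\mathbf b(F(s))\dd s.
\end{equation}
The equation \eqref{2.3} coincides with \eqref{1.1} while $m(F)$ is near $\mathcal K$.

\begin{lemma}\label{lem2.2}
For every $\tau>0$ there is $\rho_1>0$ such that the following holds when $\|F_0-M_p\|$ and $\delta$ are small enough. The problem \eqref{2.3}, \eqref{1.2} has exactly one solution $F(t)=\Psi^tF_0$ on $[0,\tau]$ with $\sup_t\|F(t)-M_p\|\le\rho_1$. It satisfies
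\begin{equation}\label{2.5}
\|F(t)-M_p\|\le C_\tau\big(\|F_0-M_p\|+\delta^{1/4}\big).
\end{equation}
The map $F_0\mapsto F$ is smooth, with each derivative bounded independently of $\delta$. If $F_0\ge0$, then $F\ge0$.
\end{lemma}

\noindent\textbf{Proof}. Since $M_p$ is invariant under the billiard flow, $h=F-M_p$ has to solve
\begin{equation}\label{2.6}
(\mathrm{Id}-\mathcal I_\delta K)h=S_\delta h_0+\mathcal I_\delta\big(Q(h,h)+\delta\mathcal N(M_p+h)\big)+\mathcal B_\delta\big(\mu_wJ[M_p+h]-M_p\big).
\end{equation}
We use the norm $\sup_{t\le\tau}\|h(t)\|$. By Lemmas \ref{lemA.1} and \ref{lem2.1}, $\mathcal I_\delta K$ is a contraction for the equivalent norm $\sup_te^{-\vartheta t}\|h(t)\|$ when $\vartheta$ is large. Hence $\mathrm{Id}-\mathcal I_\delta K$ has an inverse bounded by $C_\tau$. By the same lemmas, on the ball of radius $\rho_1$ the right side of \eqref{2.6} is smooth with bounded derivatives, and has Lipschitz constant $C_\tau(\rho_1+\delta^{1/4})$ in $h$. At $h=0$ it is $O(\|h_0\|+\delta^{1/4})$. The contraction principle and the implicit function theorem give all the assertions except positivity.

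For positivity, we write Duhamel's formula for $F$ itself, with the rate
\begin{equation}\label{2.7}
\tilde\nu=\nu[F]+\delta(1-\chi)\Gamma\ge\nu_0\lv/2.
\end{equation}
The interior source is $Q^+(F,F)$ plus a non-negative multiple of a Maxwellian, and the boundary source is $\mu_wJ[F]$. If $F_0\ge0$, the negative part $F_-$ therefore satisfies
\[
F_-\le\tilde{\mathcal I}_\delta\big(2Q^+(F_-,M_p+|h|)\big)+\tilde{\mathcal B}_\delta\big(\mu_wJ[F_-]\big),
\]
where the tildes refer to $\tilde\nu$. For $y=\sup_te^{-\vartheta t}\|F_-(t)\|$, this gives $y\le C(\vartheta^{-1/2}+\rho_1+\delta^{1/4})y$. Hence $y=0$. \hfill$\square$

\medskip
Let $U_p(t)$ be the semigroup of the linearized specular problem
\begin{equation}\label{2.8}
g=S_0g_0+\mathcal I_0Kg.
\end{equation}
It satisfies $\|U_p(t)\|\le Ce^{Ct}$ and preserves $\X_0$.

\begin{lemma}\label{lem2.3}
If $\|F_0-M_p\|\le\rho$, and $\rho$ and $\delta$ are small, then
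\[
\|D\Psi^\tau(F_0)-U_p(\tau)\|\le e^{-\nu_0\tau}+C_\tau(\rho+\delta^{1/4}).
\]
\end{lemma}

\noindent\textbf{Proof}. Let $\|g_0\|=1$, $g=D\Psi^t(F_0)g_0$ and $g^0=U_p(t)g_0$. Differentiating \eqref{2.6} and using \eqref{2.5}, we get $(\mathrm{Id}-\mathcal I_\delta K)g=S_\delta g_0+O(\rho+\delta^{1/4})$. Thus $f=g-g^0-(S_\delta-S_0)g_0$ satisfies
\[
(\mathrm{Id}-\mathcal I_\delta K)f=\mathcal I_\delta K(S_\delta-S_0)g_0+(\mathcal I_\delta-\mathcal I_0)Kg^0+O(\rho+\delta^{1/4}).
\]
By \eqref{2.2}, $|(S_\delta-S_0)g_0|\le C\delta^{1/4}\kappa^{-1/2}w$. So the first term on the right is $O(\delta^{1/4})$ by \eqref{A.2}. By \eqref{A.2} again, $|Kg^0|\le C_\tau\lv^{1/2}w$, with no singular factor. So the second term is $O(\delta^{1/4})$ by \eqref{2.2}. We conclude with $\|(S_\delta-S_0)(\tau)\|\le e^{-\nu_0\tau}$. \hfill$\square$

\section{$L^\infty$ decay for the linearized specular problem}\label{sec3}

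\begin{proposition}\label{prop3.1}
There are $C,\lambda>0$ such that $\|U_p(t)g_0\|\le Ce^{-\lambda t}\|g_0\|$ for all $p\in\overline O$, $g_0\in\X_0$ and $t\ge0$.
\end{proposition}

In the next two lemmas $p$ is fixed, and ``solution'' refers to the linearized specular problem \eqref{2.8}, started at any time.

\begin{lemma}\label{lem3.2}
Let $g_n$ be solutions on $[-\tau_n,0]$, with $\tau_n\to\infty$ and $\sup_{n,t}\|g_n(t)\|<\infty$. If $g_n\to0$ in distributions, then $\|g_n(t)\|\to0$ for every $t\le0$. In general, a subsequence of $g_n$ converges in $\X$, for every $t\le0$, to a bounded solution on $(-\infty,0]$.
\end{lemma}

\noindent\textbf{Proof}. Assume first that $g_n\to0$ in distributions. We use three steps.

Step 1. \emph{Velocity averages}. Both $g_n$ and $(\partial_t+v\cdot\nabla_x)g_n$ are bounded in $L^2_{\rm loc}$. By the averaging lemma \cite{GLPS}, $\int g_n\varphi(v)\dd v\to0$ in $L^2_{\rm loc}(\mathrm dt\,\mathrm dx)$ for every $\varphi\in C_c^\infty(\R^3)$. The functions $w^{-1/2}g_n(t,x,\cdot)$ are bounded in $L^2(\R^3)$. By Lemma \ref{lemA.1}, for each $R$ the kernels $k(x;v,\cdot)w^{1/2}$ with $x\in\overline D$ and $|v|\le R$ form a compact subset of $L^2(\R^3)$. Approximating this set by finitely many test functions, we find that the bounded functions
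\[
\varrho_n(t,x)=\sup_{|v|\le R}|Kg_n(t,x,v)|
\]
tend to zero in measure on bounded sets.

Step 2. \emph{Change of variables}. We claim that for every bounded sequence $s_n\le0$ and all $x_n\in D$,
\begin{equation}\label{3.1}
\int_0^R\int_{|u|\le R}\varrho_n\big(s_n-t,\mathscr X(-t;x_n,u)\big)\dd u\dd t\to0.
\end{equation}
We may assume that $x_n\to x\in\overline D$. For almost every $u$, the backward trajectory of $(x,u)$ meets the walls only transversally. Away from the reflection times, it then depends smoothly on its initial point in $\overline D\times\R^3$. This includes the case of a reflection at time zero.

Put $A=\partial_u\mathscr X(-t_0)$ and $B=\partial_u\mathscr V(-t_0)$, where $t_0$ lies inside a free flight. The billiard flow is symplectic, so $A^{\top}B=B^{\top}A$ and $\ker A\cap\ker B=\{0\}$. Hence
\[
(A-iB)^*(A-iB)=A^{\top}A+B^{\top}B>0,
\]
and the polynomial $z\mapsto\det(A-zB)$ is not zero. On this flight, $\partial_u\mathscr X(-t)=A-(t-t_0)B$. It follows that $\det\partial_u\mathscr X(-t;x,u)\ne0$ for almost every $(t,u)$.

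Near each such $(t,u)$, the maps $(t,u)\mapsto(s_n-t,\mathscr X(-t;x_n,u))$ are diffeomorphisms with Jacobians bounded away from zero, for large $n$. Finitely many of these neighborhoods cover the domain of integration up to an arbitrarily small measure. Step 1 now gives \eqref{3.1}.

Step 3. \emph{Uniform convergence}. For $|u|\le R$, Duhamel's formula on a time interval of length $R$ gives
\[
|g_n(s_n,x_n,u)|\le Ce^{-\nu_0R}\kappa^{-1/4}w+\int_0^R\varrho_n\big(s_n-t,\mathscr X(-t;x_n,u)\big)\dd t.
\]
Since $R$ is arbitrary, \eqref{3.1} shows that $g_n(s_n,x_n,\cdot)\to0$ in $L^1_{\rm loc}$. The functions $w^{-1/2}g_n(s_n,x_n,\cdot)$ are bounded in $L^3$ and have uniformly small tails in $L^2$, so they tend to zero in $L^2$. Therefore $\varrho_n\to0$ uniformly on bounded time intervals, for each $R$. We apply Duhamel's formula once more, and use \eqref{A.2} for $|v|>R$. This gives
\[
\limsup_n\|g_n(t)\|\le Ce^{-\nu_0R}+CR^{-1/2},
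\]
which proves the first assertion.

In general, take a subsequence that converges weakly in $L^2_{\rm loc}$. The first assertion, applied to differences, shows that it is a Cauchy sequence in $\X$ for each $t$. The limit satisfies Duhamel's formula by dominated convergence. \hfill$\square$

\begin{lemma}\label{lem3.3}
Every bounded solution on $(-\infty,0]$ with values in $\X_0$ is zero.
\end{lemma}

\noindent\textbf{Proof}. Since $\frac1{2T}<\frac23$, the quadratic forms
\[
H(g)=\iint\frac{g^2}{M_p},\qquad \mathcal D(g)=\iint\frac{g(\nu-K)g}{M_p}
\]
are continuous on $\X$. We have $\mathcal D(g)\ge0$, with equality only if $g/M_p$ is a collision invariant for almost every $x$, cf.~\cite{CIP}. The billiard flow preserves $M_p$ and the Lebesgue measure. Integrating along trajectories gives $\frac{\mathrm d}{\mathrm dt}H(g)=-2\mathcal D(g)$. Thus $\int_{-\infty}^0\mathcal D(g)\dd t<\infty$.

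By Lemma \ref{lem3.2}, a subsequence of $g(\cdot-n)$ converges to a solution $g_\infty$ with values in $\X_0$, and $\mathcal D(g_\infty)=0$ for almost every $t$. Hence
\[
g_\infty/M_p=\alpha+b\cdot v+c|v|^2
\]
solves the free transport equation with specular reflection. After mollifying in time, we obtain
\[
\nabla c=0,\qquad \partial_ib_j+\partial_jb_i=-2\dot c\,\delta_{ij},\qquad \partial_tb+\nabla\alpha=0,\qquad \partial_t\alpha=0.
\]
So $b=-\dot c(t)x+b_1(t)\times x+b_0(t)$, and all the coefficients are smooth up to the wall. The specular condition gives $b\cdot x=0$ on $|x|=1$, so $\dot c=0$ and $b_0=0$. Then $\dot b_1\times x$ is a gradient. Hence $\dot b_1=0$ and $\alpha$ is constant.

Thus $g_\infty/M_p$ is a linear combination of $1$ and the components of $\phi$. Since $g_\infty\in\X_0$, we get $H(g_\infty)=0$. As $H(g(t))$ is non-increasing, it vanishes identically. Lemma \ref{lem3.2}, applied to the constant sequence $g$, shows that $g=0$ in $\X$. \hfill$\square$

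\medskip
\noindent\textbf{Proof of Proposition \ref{prop3.1}}. Fix $p$, and suppose that $\|U_p(t)|_{\X_0}\|\ge\frac12$ for all $t$. Choose unit vectors $f_n\in\X_0$ with $\|U_p(n^2)f_n\|\ge\frac14$. Choose $s_n\in[0,n^2]$ at which $e^{t/n}\|U_p(t)f_n\|$ is at least half of its supremum over $[0,n^2]$. This value is at least $e^n/8$, so $s_n\to\infty$. The solutions
\[
g_n(t)=\frac{U_p(s_n+t)f_n}{\|U_p(s_n)f_n\|}
\]
satisfy $\|g_n(0)\|=1$, and $\|g_n(t)\|\le2e$ for $-\min\{n,s_n\}\le t\le0$. This contradicts Lemmas \ref{lem3.2} and \ref{lem3.3}.

Hence $\|U_p(\tau_p)|_{\X_0}\|<\frac12$ for some $\tau_p>0$. For $p'$ near $p$ we have $|M_p-M_{p'}|\le C|p-p'|e^{-2|v|^2/5}$. Lemmas \ref{lemA.1} and \ref{lem2.1} then show that $U_p(\tau_p)-U_{p'}(\tau_p)=O(|p-p'|)$ in operator norm. The semigroup property and a finite covering of $\overline O$ complete the proof. \hfill$\square$

\section{Invariant manifold for the nonlinear system}\label{sec4}

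\begin{proposition}\label{prop4.1}
Let $r\in\mathbb N$. For all small $\delta>0$, the problem \eqref{1.1}--\eqref{1.2} carries a vector field $G_\delta$ on $\mathcal K$, with $c=\delta$ and $m(\mathcal E(p))=p$. Moreover, $G_\delta\to G$ in $C^r$ on a neighborhood of $\mathcal K$ as $\delta\to0$.
\end{proposition}

\noindent\textbf{Proof}. Step 1. \emph{The invariant graph}. By Proposition \ref{prop3.1}, we can fix $\tau$ such that
\[
\|U_p(\tau)|_{\X_0}\|+e^{-\nu_0\tau}\le\tfrac14\qquad\text{for all }p\in\overline O.
\]
Write a function of unit mass as $F=M_p+h$, with $p=m(F)$ and $h\in\X_0$. Take $\rho\ll\rho_1$, so that the uniqueness in Lemma \ref{lem2.2} makes \eqref{2.3} a local semiflow in the variables $(p,h)$.

We check the hypotheses of Lemma \ref{lemA.2}. Formula \eqref{2.4} is (H1), with $b(p,h)=\chi(p)\mathbf b(M_p+h)$. Lemma \ref{lem2.2} and \eqref{2.4} give (H2). Since $h(\tau)=\Psi^\tau F_0-M_{p(\tau)}$, Lemma \ref{lem2.3} gives
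\[
\|\partial h(\tau)/\partial h_0\|\le\tfrac14+C_\tau(\rho+\delta^{1/4})\le\tfrac12
\]
for small $\rho$ and $\delta$. Together with \eqref{2.5}, this is (H3) with $\eta=C\delta^{1/4}$.

We obtain an invariant graph $h=\varphi_\delta(p)$, with $\varphi_\delta\to0$ in $C^r_{\rm loc}(O;\X_0)$. Put
\[
\mathcal E(p)=M_p+\varphi_\delta(p),\qquad G_\delta(p)=\chi(p)\mathbf b(\mathcal E(p)).
\]
The map $\mathcal E$ is an embedding, because $m$ is a left inverse. Since $\mathbf b$ is bounded on $\X$, we have $G_\delta\to G$ in $C^r$ near $\mathcal K$.

Step 2. \emph{Verification of {\rm(E1)} and {\rm(E2)}}. The graph is the limit of the images of $\{M_p:p\in O\}$ under $\Psi^{n\tau}$. By Lemma \ref{lem2.2}, it therefore consists of non-negative functions. Each of its points lies on a solution of \eqref{2.3} that is defined for all negative times and stays on the graph. Write Duhamel's formula for this solution from $t=-\infty$, with the rate \eqref{2.7}. The interior source is at most $C\lv w$ by \eqref{A.1}, and the boundary source is at most $Cw$. Hence $\mathcal E(p)\le Cw$ by Lemma \ref{lem2.1}. Since $\mathcal N=0$ while $m(F)$ is near $\mathcal K$, this proves (E1).

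Let $F_0$ be as in (E2), and write $F_0=M_{p_0}+h_0$. Then $|p_0-z_0|+\|h_0-\varphi_\delta(p_0)\|\le Cd$. Lemma \ref{lemA.2} gives an orbit $z$ of $G_\delta$ for which the solution of \eqref{2.3} obeys the estimate in (E2). As long as $z(\delta t)\in\mathcal K$, the point $m(F(t))$ is within $C\rho_0$ of $\mathcal K$. For small $\rho_0$, the function $F$ thus solves \eqref{1.1}. \hfill$\square$

\section{Construction of the wall data}\label{sec5}

\begin{lemma}\label{lem5.1}
Let $Y$ be a harmonic polynomial on $\R^3$, and let $P$ be a divergence-free vector field whose components are harmonic polynomials. There are smooth functions $g_\eta$ and smooth tangent vector fields $f_\eta$ on $\mathbb S^2$ such that, as $\eta\to0$,
\[
\int_{\mathbb S^2}e^{-\eta x_3\,\xi\cdot x}g_\eta\dd S\to Y(\xi),\qquad \int_{\mathbb S^2}e^{-\eta x_3\,\xi\cdot x}f_\eta\dd S\to P(\xi)\qquad\text{in }C^\infty_{\rm loc}(\R^3).
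\]
\end{lemma}

\noindent\textbf{Proof}. By linearity, let $Y$ be homogeneous of degree $l$. The map $x\mapsto y=e_3-2x_3x$ sends the open upper hemisphere bijectively onto $\mathbb S^2\setminus\{e_3\}$, and $\mathrm dS(y)=4x_3\dd S(x)$. By the Funk--Hecke formula,
\[
\int_{\mathbb S^2}e^{y\cdot\xi}\,Y(y)\dd S(y)=Y(\xi)\,j_l(|\xi|^2),
\]
where $j_l$ is entire and $j_l(0)>0$. Since $-x_3x=\frac12(y-e_3)$, we get
\[
\int_{x_3>0}e^{-\eta x_3\,\xi\cdot x}\,4x_3Y(y(x))\dd S=e^{-\eta\xi_3/2}\Big(\frac\eta2\Big)^lY(\xi)\,j_l\Big(\frac{\eta^2|\xi|^2}4\Big).
\]
Dividing by $(\eta/2)^lj_l(0)$ gives a continuous $g_\eta$ with the required limit. For each $\eta$, we replace it by a smooth function that is $\eta$-close in the uniform norm.

Next, write $P=\operatorname{curl}\Pi_0$ with a polynomial field $\Pi_0$. Since $\operatorname{curl}\Delta\Pi_0=0$, we have $\Delta\Pi_0=\nabla\Delta q$ for some polynomial $q$. Then $\Pi=\Pi_0-\nabla q$ is harmonic and $P=\operatorname{curl}\Pi$. The first part gives vector fields $\pi_\eta$ whose transforms converge to $\Pi$. Taking the curl in $\xi$, we see that the tangent fields $f_\eta=-\eta x_3\,x\times\pi_\eta$ have transforms converging to $P$. \hfill$\square$

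\begin{proposition}\label{prop5.2}
Let $W_1,W_2,W_3,R$ be harmonic polynomials on $\R^3$ with
\begin{equation}\label{5.1}
\partial_1W_1+\partial_2W_2+\partial_3R=0.
\end{equation}
Let $\mathcal K\subset\R^4$ be a closed ball, $r\in\mathbb N$ and $\varepsilon>0$. There exist $\omega>0$ and wall data satisfying \eqref{1.7} with the following property. For every $\Kn>0$ and all small $\delta>0$, the problem \eqref{1.1}--\eqref{1.2} carries on $\mathcal K$ a field that is $\varepsilon$-close in $C^r(\mathcal K)$ to the field of the system
\begin{equation}\label{5.2}
\dot\xi=W(\xi)+\tfrac4{15}\zeta e_3,\qquad \dot\zeta=-\tfrac25\zeta+R(\xi)+\tfrac32W_3(\xi),\qquad(\xi,\zeta)\in\R^3\times\R.
\end{equation}
\end{proposition}

\noindent\textbf{Proof}. By Proposition \ref{prop4.1}, it suffices to approximate \eqref{5.2} by \eqref{1.6}, after a change of coordinates and a constant rescaling of time.

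Step 1. \emph{Fast rotation}. Let $A(x)=c_1e^{-c_2x_3^2}$, where $c_1,c_2>0$ are chosen so that $\int_{\mathbb S^2}A=1$ and $\int_{\mathbb S^2}Ax_3^2=\frac15$. Let $f$ be a smooth tangent field and $g$ a smooth function on $\mathbb S^2$. Define $U$ and $\Theta$ by
\[
A\,x\times U=f,\qquad U\cdot x=0,\qquad A\big(2\Theta+\tfrac12|U|^2\big)=g.
\]
On the outer sphere we take
\begin{equation}\label{5.3}
a=Ae^{\omega^2x_3^2/2},\qquad U_w=\omega e_3\times x+\frac U\omega,\qquad T_w=1+\frac\Theta{\omega^2}.
\end{equation}
On the inner sphere, if there is one, we take $a=1$, $U_w=\omega e_3\times x$ and $T_w=1$. We introduce coordinates $(u,\theta)\in\R^3\times\R$ by
\[
\Omega=\omega e_3+\frac u\omega,\qquad T=1+\frac\theta{\omega^2},\qquad\text{and put}\qquad\xi=u-\frac\theta2e_3.
\]
All limits below hold in $C^\infty_{\rm loc}$ in these coordinates.

Use $\sigma=1-x_1^2-x_2^2$ as a variable in the integral $I(s)$. For $\sigma<1-r_1^2$, the volume element is $2\pi\sqrt\sigma\dd\sigma$. Hence $I(s)=\pi^{3/2}e^ss^{-3/2}(1+O(e^{-cs}))$ for some $c>0$, and the derivatives of the error are also exponentially small. By symmetry, $L=\Omega I'/I$ and $E=\frac32T+\frac12|\Omega|^2I'/I$. Up to exponentially small terms, therefore,
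\[
L=\Omega-\frac{3T\Omega}{|\Omega|^2},\qquad E=\frac{|\Omega|^2}2.
\]
As $\omega\to\infty$, this gives
\begin{equation}\label{5.4}
\omega\dd L\to\mathrm du,\qquad \omega^2(\mathrm dE-\Omega\cdot\mathrm dL)=3\omega^2\Big(\mathrm dT-\frac{T\,\Omega\cdot\mathrm d\Omega}{|\Omega|^2}\Big)+o(1)\to3\dd\theta-3\dd u_3.
\end{equation}

On the outer sphere, $J[M_p]=J_0\,e^{-(\Omega\cdot x)^2/2T}$ with $J_0=(T/2\pi)^{1/2}e^s/I(s)$. If $c_\omega$ is the value of $J_0$ at $(u,\theta)=0$, then $J_0/c_\omega\to1$. Moreover,
\[
\frac{(\Omega\cdot x)^2}{2T}=\frac{\omega^2x_3^2}2+x_3\,\xi\cdot x+O(\omega^{-2}).
\]
Hence $aJ[M_p]/c_\omega\to Ae^{-x_3\xi\cdot x}$ on the outer sphere. On the inner sphere, $J[M_p]\le J_0e^{-(1-r_1^2)s}$, and its contribution is exponentially small. After a rescaling of time by $c_\omega$, it follows from \eqref{5.4} that \eqref{1.6} converges to
\begin{equation}\label{5.5}
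\left\{\begin{aligned}
\dot u&=\mathsf F(\xi)-\mathsf D(\xi)u,\\
3\dot\theta-3\dot u_3&=\mathsf H(\xi)-2\theta\,\mathsf A(\xi)-u\cdot\mathsf F(\xi)+\tfrac12u\cdot\mathsf D(\xi)u,
\end{aligned}\right.
\end{equation}
where
\[
(\mathsf F,\mathsf H,\mathsf A,\mathsf D)(\xi)=\int_{\mathbb S^2}e^{-x_3\,\xi\cdot x}\big(f,\ g,\ A,\ A(\mathrm{Id}-x\otimes x)\big)\dd S.
\]
Note that $\mathsf A(0)=1$ and $\mathsf D(0)=\operatorname{diag}(\frac35,\frac35,\frac45)$.

Step 2. \emph{Small scales}. Put
\[
P=\big(\tfrac35\xi_1+W_1,\ \tfrac35\xi_2+W_2,\ -\tfrac65\xi_3+R\big),\qquad Y=3R-6W_3-10\xi_3.
\]
By \eqref{5.1}, $\operatorname{div}P=0$. Take $f=\eta f_\eta$ and $g=\eta g_\eta$ from Lemma \ref{lem5.1}, and replace $(u,\theta)$ by $(\eta u,\eta\theta)$. Then $\mathsf F(\eta\xi)/\eta\to P(\xi)$ and $\mathsf H(\eta\xi)/\eta\to Y(\xi)$. As $\eta\to0$, the system \eqref{5.5} converges to
\[
\dot u=P(\xi)-\mathsf D(0)u,\qquad 3\dot\theta-3\dot u_3=Y(\xi)-2\theta.
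\]
We use the linear coordinates $\xi$ and $\zeta=u_3+\frac32\xi_3$, in which $\theta=2(u_3-\xi_3)$. The first equation gives $\dot\xi_j=W_j$ for $j=1,2$, and $\dot u_3=R-\frac45\zeta$. The second becomes
\[
6\dot\xi_3=3\dot u_3-Y+4(u_3-\xi_3)=6W_3+\tfrac85\zeta.
\]
This is \eqref{5.2}.

Finally, we choose $\eta$ small, then $\omega$ large, and then $\delta$ small. Since $U$ and $\Theta$ are fixed before $\omega$, the data \eqref{5.3} satisfy \eqref{1.7}, and all temperatures lie in $(\frac78,\frac98)$. Only the choice of $\delta$ depends on $\Kn$. \hfill$\square$

\section{Universal return maps: Proof of Theorem \ref{thm1}}\label{sec6}

We call a system on $\R^3$ \emph{admissible} if it has the form
\begin{equation}\label{6.1}
\left\{\begin{aligned}
y_1'&=A_1(s,y_1)+b(s)y_2,\\
y_2'&=A_2(s,y_1)+c(s)y_2+y_3,\\
y_3'&=A_3(s,y_1),
\end{aligned}\right.\qquad0\le s\le\tau,
\end{equation}
where $\tau>0$, $A_j\in C_c^\infty((0,\tau)\times\R)$, $b,c\in C_c^\infty(0,\tau)$ and $\int_0^\tau b=0$. The term $y_3$ will come from the friction term $\frac4{15}\zeta e_3$ in \eqref{5.2}. The next lemma is an approximation by shear-like maps, in the spirit of \cite{AL,Tur}.

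\begin{lemma}\label{lem6.1}
The embedding $\psi$ is a limit in $C^r(\mathbb B)$ of time-$\tau$ maps of admissible systems.
\end{lemma}

\noindent\textbf{Proof}. Let $\mathcal G$ be the closure of the set of these maps in $C^\infty_{\rm loc}(\R^3;\R^3)$. Admissible systems can be concatenated, so $\mathcal G$ is closed under composition. Let $E_{ij}(\alpha)$ be the linear map that adds $\alpha y_j$ to $y_i$. Zero controls give $E_{23}(\tau)\in\mathcal G$ for every $\tau>0$.

If we compress given controls to a time interval of vanishing length and increase their size accordingly, the term $y_3$ disappears in the limit. Hence $\mathcal G$ contains the flows of all fields $A(y_1)$ with $A\in C_c^\infty(\R;\R^3)$. In the limit it contains $E_{21}(\alpha)$ and $E_{31}(\alpha)$. Now apply four successive pulses: a pulse of $b$ with integral $\alpha$, a pulse of $c$ that doubles $y_2$, a pulse of $b$ with integral $-\alpha$, and a pulse of $c$ that halves $y_2$. The result is $E_{12}(-\alpha)$, which thus belongs to $\mathcal G$ for every $\alpha\in\R$.

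The maps $E_{12}$ and $E_{21}$ generate $\operatorname{diag}(-1,-1,1)$, which conjugates $E_{23}(\tau)$ to $E_{23}(-\tau)$. Commutators then give $E_{13}$ and $E_{32}$, so $SL_3(\R)\subset\mathcal G$. By conjugation, $\mathcal G$ contains the flow of every field $A(\ell\cdot y)$ with $A\in C_c^\infty(\R;\R^3)$ and $\ell\ne0$. By the Lie--Trotter formula, it contains the flow of every finite sum of such fields. These sums are dense in $C^\infty_{\rm loc}$, since every polynomial is a linear combination of powers of linear forms. Discretizing time, we see that $\mathcal G$ contains the time-one map of every compactly supported smooth time-dependent field.

Finally, the embeddings $t^{-1}(\psi(ty)-\psi(0))+t\psi(0)$ join $D\psi(0)$ to $\psi$, and $D\psi(0)$ can be joined to the identity in $GL_3^+(\R)$. By isotopy extension, $\psi$ is the restriction to $\mathbb B$ of such a time-one map. \hfill$\square$

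\medskip
\noindent\textbf{Proof of Theorem \ref{thm1}}. Fix an admissible system whose time-$\tau$ map is $\varepsilon/2$-close to $\psi$ in $C^r(\mathbb B)$.

Step 1. \emph{Suspension}. Choose $N>1$ such that the orbits starting in $\mathbb B$ satisfy $|y|<N$ for $0\le s\le\tau$. For $|y_1|\le2N$, put
\[
X=\sqrt{2(y_1+3N)}\,(\cos\varphi,\sin\varphi)\in\R^2,\qquad\varphi=2\pi s/\tau.
\]
Then $\mathrm dX_1\wedge\mathrm dX_2=\mathrm dy_1\wedge\mathrm d\varphi$. Since $\int b=0$, there is a periodic function $q(\varphi)$ with $\mathrm dq/\mathrm d\varphi=b$, and $b\,\partial_{y_1}=\nabla^\perp q:=(\partial_2q,-\partial_1q)$. Thus \eqref{6.1} becomes an autonomous system
\begin{equation}\label{6.2}
X'=\mathbf A(X)+y_2\nabla^\perp q(X),\qquad y_2'=A_2(X)+c(X)y_2+y_3,\qquad y_3'=A_3(X),
\end{equation}
whose coefficients are smooth on a closed annulus.

The set $\Sigma=\{\varphi=0,\ |y|<2N\}$ is a cross-section, and the first return map on $\mathbb B$ is the time-$\tau$ map of \eqref{6.1}. This map depends continuously, in $C^r$, on the vector field. By polynomial approximation on the annulus, we may assume that $\mathbf A,q,A_2,c,A_3$ are polynomials in $X$. Let $\mathcal K\subset\R^4$ be a closed ball whose interior contains $\overline\Sigma$ and the orbit segments just considered.

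Step 2. \emph{Harmonic extension}. For polynomials $f_0,f_1$ in $X=(\xi_1,\xi_2)$, let
\[
[f_0,f_1]=\sum_{k\ge0}\Big(\frac{\xi_3^{2k}}{(2k)!}(-\Delta_X)^kf_0+\frac{\xi_3^{2k+1}}{(2k+1)!}(-\Delta_X)^kf_1\Big).
\]
This is the harmonic polynomial with Cauchy data $(f_0,f_1)$ on $\xi_3=0$. For $\sigma>0$, put
\begin{gather*}
(W_1,W_2)=\big[\sigma^{-1}\mathbf A,\ \sigma^{-3}\nabla^\perp q+\tfrac{15}4\nabla A_3\big],\\
W_3=\big[\sigma A_2,\ \sigma^{-1}c\big],\qquad R=\big[\tfrac{15}4A_3,\ -\sigma^{-1}\operatorname{div}\mathbf A\big].
\end{gather*}
The harmonic polynomial $\partial_1W_1+\partial_2W_2+\partial_3R$ has zero Cauchy data, because $\operatorname{div}\nabla^\perp q=0$. So \eqref{5.1} holds.

In \eqref{5.2}, substitute $\xi_3=\sigma^2y_2$, $\zeta=\frac{15}4\sigma y_3$ and $t=\sigma s$. We obtain
\begin{align*}
X'&=\sigma(W_1,W_2)=\mathbf A+y_2\nabla^\perp q+O(\sigma),\\
y_2'&=\sigma^{-1}W_3+y_3=A_2+cy_2+y_3+O(\sigma),\\
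y_3'&=\tfrac4{15}R+\tfrac25W_3-\tfrac25\sigma y_3=A_3+O(\sigma),
\end{align*}
with errors measured in $C^r(\mathcal K)$. We fix $\sigma$ small, and apply Proposition \ref{prop5.2} with a sufficiently small error on a ball containing the image of $\mathcal K$. The resulting problem carries on $\mathcal K$ a field as close to \eqref{6.2} as we wish. Its first return map is then $\varepsilon$-close to $\psi$. \hfill$\square$

\section{The Lorenz attractor: Proof of Theorem \ref{thm2}}\label{sec7}

Step 1. \emph{A slow-fast system}. Let $h=-\partial_1V_1-\partial_2V_2$, and put
\[
R_0=\int_0^{\xi_3}h(\xi_1,\xi_2,t)\dd t+q(\xi_1,\xi_2),
\]
where the polynomial $q$ solves $\Delta q=-\partial_3h|_{\xi_3=0}$. Then $R_0$ is harmonic and $\partial_3R_0=h$. For $\sigma>0$, the harmonic polynomials
\[
W=\sigma\big(V_1,\ V_2,\ \tfrac12V_3-\tfrac13R_0\big),\qquad R=\sigma R_0
\]
satisfy \eqref{5.1}. In the coordinates $z=\xi+\frac23\zeta e_3$ and $\zeta$, the system \eqref{5.2} reads
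\begin{equation}\label{7.1}
\dot z=\sigma V\big(z-\tfrac23\zeta e_3\big),\qquad \dot\zeta=-\tfrac25\zeta+\sigma\big(\tfrac12R_0+\tfrac34V_3\big)\big(z-\tfrac23\zeta e_3\big).
\end{equation}

Step 2. \emph{Reduction to three dimensions}. Let $O$ be an open ball containing $\mathcal K$. By Proposition \ref{prop5.2}, there are wall data such that, for small $\delta$, the problem \eqref{1.1}--\eqref{1.2} carries on $\overline O\times[-2,2]$ a field that differs from \eqref{7.1} by at most $\sigma^2$ in $C^{r+2}$.

Multiply the $z$-component of this field by a cutoff in $C_c^\infty(O)$ that equals $1$ near $\mathcal K$. We apply Lemma \ref{lemA.2} with $\sigma$ in place of $\delta$, and with $Y=\R$, $\rho=1$ and $\tau=2$. Its hypotheses hold with $\eta=O(\sigma)$ and with $C_0$ independent of $\sigma$, because $\partial\zeta(2)/\partial\zeta_0=e^{-4/5}+O(\sigma)<\frac12$. We obtain an exponentially attracting invariant graph $\zeta=\varphi(z)$. On it, $\dot z=\sigma Z(z)$, where $Z\to V$ in $C^r(\mathcal K)$ as $\sigma\to0$.

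Compose the embedding of the four-dimensional field with $z\mapsto(z,\varphi(z))$. Then (E1) is immediate. Property (E2) follows from (E2) for the four-dimensional field and the tracking estimate of Lemma \ref{lemA.2}. Fixing $\sigma$ small proves the first assertion.

Step 3. \emph{The Lorenz field}. The components of
\[
V(z)=\big(10(z_2-z_1),\ 28z_1-z_2-z_1z_3,\ z_1z_2-\tfrac83z_3\big)
\]
are harmonic. Tucker \cite{Tu} proved that $V$ has a robust strange attractor; see also \cite{AM,MPP}. That is, there is a bounded trapping region in which the maximal invariant set $\Lambda$ of every field sufficiently $C^2$-close to $V$ is a transitive, singular-hyperbolic attractor. This is what we call a Lorenz attractor. By \cite[Theorem B and Corollary 2]{APPV}, it supports a physical measure that has a positive Lyapunov exponent and satisfies the entropy formula. In particular, its topological entropy is positive.

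Apply the first assertion with $r\ge3$, with $\varepsilon$ small, and with a ball $\mathcal K$ whose interior contains the closure of the forward orbit of the trapping region. By (E1) and (E2), the set $\mathcal A=\mathcal E(\Lambda)$ has all the stated properties. \hfill$\square$

\appendix
\section{Some useful estimates}\label{appA}

\begin{lemma}\label{lemA.1}
For $x\in D$ and $f,g\in\X$,
\begin{equation}\label{A.1}
|Q^+(f,g)|\le C\lv w\|f\|\|g\|,\qquad|\nu[g]|\le C\lv\|g\|.
\end{equation}
If $|M|\le e^{-2|v|^2/5}$ and $|h|\le\kappa^{-1/2}w$, then
\begin{equation}\label{A.2}
Q^+(|h|,|M|)+|M|\,\nu[|h|]\le C\lv^{1/2}w.
\end{equation}
Moreover, $K$ has an integral kernel $k(x;v,u)$, and $(x,v)\mapsto k(x;v,\cdot)w^{1/2}$ is continuous from $\overline D\times\R^3$ to $L^2(\R^3)$.
\end{lemma}

\noindent\textbf{Proof}. We have $\kappa(x,u)\ge|u\cdot e|/|u|$ with $e=x/|x|$, or with any unit vector $e$ if $x=0$. This gives the bound for $\nu[g]$. For the gain term, we use $w(v')w(v_*')=w(v)w(v_*)$ and the Cauchy--Schwarz inequality in $\sigma$. Since $\sigma\cdot e$ is uniformly distributed on $[-1,1]$,
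\[
\int_{\mathbb S^2}\kappa(x,v')^{-1/2}\dd\sigma\le C\Big(\frac{|v|+|v_*|}{|v-v_*|}\Big)^{1/2},
\]
and the same holds for $v_*'$. Integration against $|v-v_*|w(v_*)\dd v_*$ gives \eqref{A.1}.

For \eqref{A.2}, we use Carleman's representation \cite{CIP},
\[
Q^+(h,M)(v)=c_0\int_{\R^3}\frac{h(u)}{|u-v|}\int_{y\perp u-v}M(v+y)\dd y\dd u.
\]
Put $\ell=|u-v|$ and $z=v\cdot(u-v)/\ell$. The inner integral is at most $Ce^{-2z^2/5}$, and
\[
-\tfrac25z^2+\tfrac13(|v|^2-|u|^2)=-\tfrac25z^2-\tfrac23\ell z-\tfrac13\ell^2\le-\tfrac1{18}\ell^2.
\]
So the kernel, multiplied by $w(u)/w(v)$, is at most $C\ell^{-1}e^{-c\ell^2}$ for some $c>0$. The kernel $C|M(v)|\ell$ of the second term obeys the same bound. Integrating first over planes orthogonal to $e$, we get
\[
\int_{\R^3}\ell^{-1}e^{-c\ell^2}\frac{|u|^{1/2}}{|u\cdot e|^{1/2}}\dd u\le C\lv^{1/2},
\]
which proves \eqref{A.2}. Finally, $k$ is continuous for $u\ne v$ and bounded by $C(\ell^{-1}+\ell)$. This gives the last assertion. \hfill$\square$

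\medskip
The following lemma is a form of the slow manifold theorem \cite{Fen,HPS}. We include the proof, since our semiflow is not continuous in time in the norm of $\X$.

\begin{lemma}\label{lemA.2}
Let $Y$ be a Banach space, $O\subset\R^k$ open, $\mathcal K'\subset O$ compact, $r\in\mathbb N$ and $\tau,\rho,C_0>0$. Consider a local semiflow $(p_0,h_0)\mapsto(p(t),h(t))$ on $O\times Y$, defined for $0\le t\le\tau$ when $\|h_0\|\le\rho$. Assume the following for such data.

{\rm(H1)} $p(t)=p_0+\delta\int_0^tb(p(s),h(s))\dd s$, where $b$ is defined for $h$ in a ball containing all $h(t)$, and $b(p,h)=0$ for $p\notin\mathcal K'$.

{\rm(H2)} The function $b$ and, for each $t\le\tau$, the map $(p_0,h_0)\mapsto(\delta^{-1}(p(t)-p_0),h(t))$ have $C^{r+2}$ norm at most $C_0$.

{\rm(H3)} $\|\partial h(\tau)/\partial h_0\|\le\frac12$, and $\|h(t)\|\le\eta$ for $t\le\tau$ if $h_0=0$.

\noindent If $\delta$ and $\eta$ are small in terms of the other data, then there is $\varphi\in C^r(O;Y)$ whose graph is invariant, and $\varphi\to0$ in $C^r_{\rm loc}$ as $\eta\to0$. The graph is the uniform limit of the images of $O\times\{0\}$ at the times $n\tau$. Every solution with $\|h_0\|\le\rho$ is global, and there is a solution of $\dot{\tilde p}=\delta b(\tilde p,\varphi(\tilde p))$ with
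\[
|p(t)-\tilde p(t)|+\|h(t)-\varphi(\tilde p(t))\|\le Ce^{-\lambda t}\|h_0-\varphi(p_0)\|,\qquad\lambda=\tau^{-1}\log\tfrac43.
\]
\end{lemma}

\noindent\textbf{Proof}. Write the time-$\tau$ map as $\mathcal T(p,h)=(p+\delta f(p,h),g(p,h))$. It preserves $\{\|h\|\le\rho\}$ if $2\eta\le\rho$, so solutions are global. A point $p\notin\mathcal K'$ does not move.

Step 1. \emph{Graph transform}. Consider functions $\varphi$ with $\|\varphi\|\le2\eta$ and $\|D^j\varphi\|\le C_j$ for $1\le j\le r+2$. For small $\delta$, the map $\iota(p)=p+\delta f(p,\varphi(p))$ is a diffeomorphism of $O$. So $\mathcal T$ sends the graph of $\varphi$ to the graph of $\tilde\varphi=g(\cdot,\varphi)\circ\iota^{-1}$. We have $\|\tilde\varphi\|\le2\eta$, and the chain rule gives
\[
\|D^j\tilde\varphi\|\le\tfrac12C_j+\Pi_j(C_0,\dots,C_{j-1})+O(\delta)
\]
with polynomials $\Pi_j$. Choosing $C_j=2\Pi_j+2$ inductively, and then $\delta$ small, we see that this class is preserved.

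Let $(p',h')=\mathcal T(p,h)$. Comparing this point with $\mathcal T(p,\varphi(p))$, we get
\begin{equation}\label{A.3}
\|h'-\tilde\varphi(p')\|\le\big(\tfrac12+C_0C_1\delta\big)\|h-\varphi(p)\|\le\tfrac34\|h-\varphi(p)\|.
\end{equation}
Thus $\varphi\mapsto\tilde\varphi$ is a contraction in the uniform norm, and the iterates of $0$ converge to a fixed point $\varphi$. Interpolation with the $C^{r+2}$ bounds shows that the convergence holds in $C^{r+1}_{\rm loc}$, and that $\varphi\to0$ in $C^r_{\rm loc}$ as $\eta\to0$.

Step 2. \emph{Invariance}. Let $\Psi^t$ denote the semiflow, and let $0\le t\le\tau$. Any point $z$ of the graph equals $\mathcal T^nz_n$ for some $z_n$ on the graph. The $h$-component of $\Psi^tz_n$ is at most $(1+2C_0)\eta\le\rho$, and $\Psi^tz=\mathcal T^n\Psi^tz_n$. By \eqref{A.3}, letting $n\to\infty$, the point $\Psi^tz$ lies on the graph.

Step 3. \emph{Tracking}. Let $d=\|h_0-\varphi(p_0)\|$. By \eqref{A.3}, (H2) and Step 2, we have $\|h(t)-\varphi(p(t))\|\le Cde^{-\lambda t}$ for all $t\ge0$. Put $\tilde b(p)=b(p,\varphi(p))$, extended by zero to a Lipschitz function on $\R^k$. Then $e(t)=b(p(t),h(t))-\tilde b(p(t))$ is $O(de^{-\lambda t})$. For small $\delta$, the right side of
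\[
y(t)=-\delta\int_t^\infty\big\{\tilde b(p(s)+y(s))-\tilde b(p(s))-e(s)\big\}\dd s
\]
is a contraction in the norm $\sup_te^{\lambda t}|y(t)|$. Its fixed point satisfies $|y(t)|\le C\delta de^{-\lambda t}$, and $\tilde p=p+y$ is the required solution. \hfill$\square$

\end{document}
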